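\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thma}{Theorem A}
\newtheorem*{corb}{Corollary B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\operatorname{Mod}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\step}[1]{\smallskip\noindent\textit{\underline{#1}}:}

\begin{document}

\title[Arbitrary signature in every genus at least three]{Lefschetz fibrations with arbitrary signature\\ in every genus at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $g\geq 3$, we realize every integer as the signature of a genus--$g$ Lefschetz fibration over the $2$--sphere, with spin total space if desired when the integer is divisible by $16$. This range of genera is optimal. As applications, we realize all sufficiently large simply-connected homeomorphism types with a given signature and odd $b_2^+$ in each such genus, and we obtain Lefschetz fibrations over the $2$--sphere whose slopes approach $9$.
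\end{abstract}

\maketitle

\section{Introduction}

After blow-ups, every closed symplectic $4$--manifold admits a Lefschetz fibration over the $2$--sphere \cite{Donaldson, GS}, but little control is available on the genus of the fiber. It is therefore natural to ask which invariants occur in a given genus. In genus one and two the signature is always negative \cite{GS, Matsumoto}, and for a long time this was expected to hold in all genera. Baykur and Hamada \cite{BH1} disproved this by realizing every signature, and every multiple of $16$ by spin examples, in the genera $g=8d+1\geq 9$. They asked what happens for $3\leq g\leq 8$, and recently realized every signature in each odd genus $g\geq 7$ \cite[Theorem~C]{BH2}. As far as we know, no example of non-negative signature has been found in an even genus, or in any genus below $7$. We settle the problem in all genera.

\begin{thma}
Let $g\geq 3$ and $\sigma\in\Z$. There are infinitely many pairwise non-homeomorphic, simply-connected, minimal symplectic $4$--manifolds of signature $\sigma$, each admitting a genus--$g$ Lefschetz fibration over the $2$--sphere with a section and with irreducible fibers. They can be chosen to be non-spin for every $\sigma$, and to be spin for every $\sigma$ divisible by $16$.
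\end{thma}

The bound on $g$ is sharp by the results just quoted, and the divisibility condition is sharp by Rokhlin's theorem.

The constructions of \cite{BH1, BH2} rest on the breeding technique of \cite{Baykur, Hamada}: relations on small surfaces are embedded in a larger one so that all negative Dehn twists cancel against positive ones. We also embed small relations, but we ask much less of the cancellation. The negative twists only have to match the positive ones in number and in topological type. When the relations are iterated $N$ times, the resulting mismatch is a product of boundedly many commutators $[h,T]$ in which $h$ does not depend on $N$. Such a commutator has a positive factorization whose length and signature are independent of $T$, so it is negligible for large $N$. The existence of a fibration with positive signature is thus reduced to a system of four linear equations. We solve it using the $2$--chain relation and one relation on the $4$--holed torus, which comes from an explicit family of cubic curves.

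That $t_a^Nt_b^{-N}$ is a single commutator for equivalent curves $a,b$ is a familiar tool in the study of commutator lengths \cite{EKKOS, BKM}, and related identities give the long positive factorizations of \cite{DKP}. Our last step, from signature zero to all signatures by means of lantern and $5$--chain relations, follows \cite{BH1}.

We can also prescribe the Euler characteristic, once it is large. For $g=9$ and spin manifolds of signature zero, the next statement is contained in \cite[Corollary~C]{BH1}, with an explicit bound.

\begin{corb}
For each $g\geq 3$ and $\sigma\in\Z$ there is a constant $b_0$ such that every closed, smooth, oriented, simply-connected $4$--manifold with signature $\sigma$ and odd $b_2^+\geq b_0$ is homeomorphic to the total space of a genus--$g$ Lefschetz fibration over the $2$--sphere.
\end{corb}

The \emph{slope} of a Lefschetz fibration with $n$ nodes and signature $\sigma$ is the number $4(3\sigma+2n)/(\sigma+n)$. It exceeds $8$ exactly when $\sigma>0$. Altun\"oz and \c{C}engel \cite{AC} realized each rational number in $(2,8)$ as a slope in some large genus, depending on the number. Our method, together with the examples of \cite{CK} and \cite{BSS}, gives more.

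\begin{thmc}
For each $g\geq 3$, every rational number in $(2,\frac{129}{16})$ is the slope of a genus--$g$ Lefschetz fibration over the $2$--sphere. For $g=19$ the same holds for every rational number in $(2,9)$, and there are simply-connected genus--$19$ examples with $\sigma\to\infty$ and $\eu-3\sigma$ bounded.
\end{thmc}

Section~2 collects what we need on signatures and spin mapping class groups. In Section~3 we build five relators. We combine them in Section~4 to prove Theorem~A, and we prove Corollary~B and Theorem~C in Section~5.

\medskip
\noindent\textit{Conventions:} Lefschetz fibrations are relatively minimal and have at least one node, and the base is $S^2$ unless we say otherwise. They carry Gompf--Thurston symplectic forms. In an achiral fibration, nodes of both signs and null-homotopic vanishing cycles are allowed. We write $\Sigma_g^b$ for a genus--$g$ surface with $b$ boundary components, and $\Sigma_{g,1}$ for a closed one with a marked point $*$. The right-handed Dehn twist along $c$ is $t_c$, and $[a,b]=aba^{-1}b^{-1}$. For a word $\rho$ in Dehn twists, $|\rho|$ is its length and $\varepsilon(\rho)$ is its exponent sum. We refer to \cite{FM, GS} for background.

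\section{Signatures and spin structures of relators}

Throughout, $g\geq 3$, $\Sigma=\Sigma_{g,1}$ and $G=\M(\Sigma)$. Curves and subsurfaces of $\Sigma$ avoid $*$.

\subsection{Signatures}
Let $\mathcal F$ be the free group on the symbols $t_c$, where $c$ runs over the isotopy classes of curves in $\Sigma$ that are essential in the closed surface. A \emph{relator} is a word $\rho$ in these symbols that is trivial in $G$. It prescribes an achiral Lefschetz fibration $X_\rho\to S^2$ with a section, and we put $\sigma(\rho)=\sigma(X_\rho)$; compare \cite{EN}. In $\M(\Sigma_g^1)$ we have $\rho=t_\delta^{m(\rho)}$, where $\delta$ is the boundary curve, and the section has self-intersection $-m(\rho)$. If $\rho$ is a positive word, then $X_\rho$ is a Lefschetz fibration with $\eu(X_\rho)=4-4g+|\rho|$.

The number $\sigma(\rho)$ is unchanged by cyclic permutations, Hurwitz moves and global conjugations. It is additive under products, by Novikov additivity. Reversing the orientation of the base shows that $\sigma(\rho^{-1})=-\sigma(\rho)$, and in particular $\sigma(t_ct_c^{-1})=0$. So $\sigma$ is a conjugation-invariant homomorphism on the kernel of $\mathcal F\to G$. It is onto $\Z$, as the lantern relator below shows. The quotient $\widehat G=\mathcal F/\ker\sigma$ is therefore a central extension of $G$ by an infinite cyclic group $\langle z\rangle$, in which
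\begin{equation}\label{eq:central}
\rho=z^{\sigma(\rho)}\ \text{ for every relator }\rho,\qquad\text{and}\qquad h\,t_c\,h^{-1}=t_{h(c)}\ \text{ for all } h\in\widehat G.
\end{equation}
For the second identity it suffices to take $h=t_d^{\pm1}$, and then a Hurwitz move turns the relator in question into two canceling pairs. In particular, twists along disjoint curves commute in $\widehat G$.

Suppose that $\rho$ is supported in a connected subsurface $S$ and is already trivial in $\M(S)$. Then $X_\rho$ is the union of an achiral fibration with fiber $S$ and the product of a surface with $S^2$, glued along their boundaries. By Novikov additivity, we may compute $\sigma(\rho)$ after capping off $S$ with disks instead. Each twist $t_c^{\pm1}$ whose curve becomes null-homotopic then contributes $\mp1$. If $S$ has genus one, and the twists of $\rho$ along curves that do not separate $S$ are twelve in number and all positive, then what remains is the elliptic surface $E(1)$. So in this case
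\begin{equation}\label{eq:genusone}
\sigma(\rho)=-8-(\varepsilon(\rho)-12)=4-\varepsilon(\rho).
\end{equation}
We also use the following values from \cite{EN}, where boundary twists are written with negative exponents. The lantern relator has signature $+1$. The $2$--chain, $4$--chain and $5$--chain relators have signatures $-7$, $-23$ and $-16$, and contain $12$, $40$ and $30$ positive twists, respectively. Finally, we fix a chain $c_1,\dots,c_{2g}$ in $\Sigma$. The positive relator
\[ \Gamma=(t_{c_1}\cdots t_{c_{2g}})^{4g+2} \]
has signature $-4g(g+1)$ by \cite{Endo}, and its curves normally generate $\pi_1(\Sigma_g)$.

\subsection{Spin structures}
A quadratic form on a surface is a function $q$ on its first $\Z_2$--homology with $q(a+b)=q(a)+q(b)+a\cdot b$. On a surface with at most one boundary component, two forms with the same Arf invariant differ by a diffeomorphism, which can be taken to fix the boundary and a marked point \cite{Johnson}. We use the following criterion in the form given in \cite[Section~2]{BH1}.

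\begin{thm}[Stipsicz \cite{Stipsicz}]\label{thm:spin}
For a positive relator $\rho$, the manifold $X_\rho$ is spin if and only if $m(\rho)$ is even and some quadratic form on $\Sigma_g$ takes the value $1$ on all curves of $\rho$.
\end{thm}

From now on $q$ is the unique form on $\Sigma_g$ with $q(c_1)=\dots=q(c_{2g})=1$. Let $G_q\subset G$ be its stabilizer, and let $\widehat G_q\subset\widehat G$ be the preimage of $G_q$. A curve $c$, and the twist $t_c$, are \emph{admissible} if $q(c)=1$. Admissible curves are nonseparating. Admissible twists, and squares of all twists, lie in $G_q$.

A \emph{handle} is a one-holed torus in $\Sigma$. It is \emph{odd} if $q$ has Arf invariant $1$ on it, that is, if all its nonseparating curves are admissible. Otherwise it is \emph{even}. Every handle contains an admissible curve. We will use four types of curves:
\begin{enumerate}
\item admissible curves;
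\item nonseparating curves with $q=0$;
\item boundaries of odd handles;
\item boundaries of even handles.
\end{enumerate}

\begin{lem}\label{lem:types}
The group $G_q$ acts transitively on the curves of each type, and there are four pairwise disjoint curves, one of each type.
\end{lem}

\begin{proof}
Let $(a,b)$ and $(a',b')$ be pairs of curves meeting once, with $q(a)=q(a')$ and $q(b)=q(b')$. The complements of the handles they span have the same Arf invariant, so some element of $G_q$ takes $(a,b)$ to $(a',b')$. Moreover, every nonseparating curve $a$ meets some admissible curve once: take any $b$ meeting $a$ once, and if $q(b)=0$, band-sum it with an admissible curve outside the handle spanned by $a$ and $b$. Transitivity follows for all four types. Since $g\geq3$, there are disjoint odd and even handles, because a third handle can be used to adjust the Arf invariant. Their boundaries, together with a suitable curve inside each, give the four curves.
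\end{proof}

Generation results like the next one are known; see \cite{CL, Hamenstadt, Bianchi}. We include a proof, since we need the case of a marked point and $g=3$, and since we will use the relations again in Section~5.

\begin{lem}\label{lem:gen}
The group $G_q$ is generated by admissible twists.
\end{lem}

\begin{proof}
Let $H$ be the subgroup they generate. It is normal in $G_q$.

Let $T\subset\Sigma$ be a subsurface of genus at most two with connected boundary $d_3$, and let $d_1,d_2,d_3$ bound a pair of pants in $T$, with $q(d_1)=0$. Outside $T$, choose an admissible curve $a$ and a pair of pants bounded by $d_3$, $a$ and a third curve $a'$. The two pairs of pants support a lantern relation
\begin{equation}\label{eq:lantern}
t_{d_1}t_{d_2}t_at_{a'}=t_{d_3}t_bt_{b'}.
\end{equation}
Modulo $2$ we have $[a']=[a]$ and $[b]=[b']=[a]+[d_1]$. So $a,a',b,b'$ are admissible.

The boundary twist of an odd handle lies in $H$ by the $2$--chain relation. A genus--$2$ subsurface with connected boundary and Arf invariant $1$ is the neighborhood of a $4$--chain of admissible curves, so its boundary twist lies in $H$ too. Every even handle is disjoint from some odd handle, and the two together span such a subsurface. By \eqref{eq:lantern}, the boundary twist of every even handle lies in $H$. Next, a curve $u$ of type~2 lies in an even handle $T$. Taking $d_1$ and $d_2$ parallel to $u$ in \eqref{eq:lantern}, we get $t_u^2\in H$.

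So $H$ contains the squares of all nonseparating twists. For $g\geq3$, these squares generate the kernel of $\M(\Sigma_g)\to\mathrm{Sp}(2g,\Z_2)$ \cite{Humphries}, and the orthogonal group of $q$ is generated by the transvections along vectors with $q=1$ \cite{Dieudonne}. Hence $H$ maps onto the stabilizer of $q$ in $\M(\Sigma_g)$.

It remains to show that $H$ contains the point-pushing subgroup $\pi=\pi_1(\Sigma_g,*)$. The push along an admissible simple loop is a quotient of two admissible twists. Choose standard generators $\alpha_i,\beta_i$ of $\pi$, all admissible except possibly $\beta_g$. Then $\pi/(H\cap\pi)$ is generated by $\beta_g$, so it is a quotient of $H_1(\Sigma_g;\Z)$. If $q(\beta_g)=0$, the class $\alpha_1+\beta_g$ is represented by an admissible simple loop. So the quotient is trivial in either case.
\end{proof}

\section{Five relators supported on holed tori}

We first derive a relation on the $4$--holed torus, then find two quadratic forms adapted to it, and finally embed it into $\Sigma$.

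\subsection{A relation on the $4$--holed torus}
For $w\in\C^*$, let $Z_w$ be the projective cubic $y^2=F(x)$, where
\begin{align}
F(x)&=x(x+w^2-1)^2-4w^2(x-1)\label{eq:F1}\\
&=x(x-1-w^2)^2+4w^2(x-1)^2\label{eq:F2}\\
&=(x-1-w^2)^2+(x-1)(x+w^2-1)^2.\label{eq:F3}
\end{align}
The discriminant of $F$ is $16w^6(w^4-11w^2-1)$, which has four simple zeros in $\C^*$. So the total space $Z\to\C^*$ is smooth and has exactly four singular fibers, each irreducible with one Lefschetz critical point. The sections
\[ p_1=(0,2w),\quad p_2=(0,-2w),\quad p_3=(1,w^2),\quad p_4=(1,-w^2) \]
are disjoint and avoid the nodes. Let $S\cong\Sigma_1^4$ be a regular fiber with small disks about the $p_i$ removed, and let $\delta_i$ be the boundary curve around $p_i$. The four vanishing cycles $C_1,\dots,C_4$ are nonseparating curves in $S$.

The fiber is a double cover of the $x$--sphere, branched at $\infty$ and at the roots $e_1,e_2,e_3$ of $F$. We find the monodromy about $w=0$ and $w=\infty$ by following the six points $0,1,\infty,e_1,e_2,e_3$.

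\step{Monodromy about zero}
By \eqref{eq:F2},
\[ e_1=-4w^2+O(w^4),\qquad e_{2},e_3=1+w^2\pm2iw^3+O(w^4). \]
For small $|w|$, the circles
\[ \gamma_1\colon |x|=|w|,\qquad \gamma_2\colon |x-1|=|w|,\qquad \gamma_3\colon |x-1-w^2|=|w|^{5/2} \]
enclose $\{0,e_1\}$, $\{1,e_2,e_3\}$ and $\{e_2,e_3\}$, respectively. As $w$ goes once around $0$, the first two clusters turn twice, and the third turns once more than the second. So the monodromy of the six points is $t_{\gamma_1}^2t_{\gamma_2}^2t_{\gamma_3}$.

The preimage of $\gamma_1$ is a single curve $D$, which bounds a disk containing $p_1$ and $p_2$, and $t_{\gamma_1}^2$ lifts to $t_D$. The preimage of $\gamma_3$ consists of two parallel copies of a nonseparating curve $B_3$. The preimage of $\gamma_2$ consists of two nonseparating curves $B_1$ and $B_2$, labeled so that $B_1,B_3,\delta_3$ and $B_2,B_3,\delta_4$ each bound a pair of pants. The covering involution exchanges $p_1$ and $p_2$, so only one lift of the monodromy fixes the $p_i$. It is
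\[ t_D\,t_{B_1}^2t_{B_2}^2t_{B_3}^2. \]

\step{Monodromy about infinity}
By \eqref{eq:F1},
\[ e_1=-4w^{-2}+O(w^{-4}),\qquad e_2,e_3=1-w^2\pm2w+O(w^{-1}). \]
For large $|w|$, the circles
\[ \gamma'_1\colon |x|=|w|^{-1},\qquad \gamma'_2\colon |x|=|w|,\qquad \gamma'_3\colon |x+w^2-1|=|w|^{3/2} \]
enclose $\{0,e_1\}$, $\{0,e_1,1\}$ and $\{e_2,e_3\}$. In the coordinate $x/w^2$ these clusters have sizes of order $w^{-4}$, $w^{-2}$ and $w^{-1}$. So the monodromy of the six points is $t_{\gamma'_1}^2t_{\gamma'_2}^2t_{\gamma'_3}$.

The preimage $D'$ of $\gamma'_1$ bounds a disk containing $p_1$ and $p_2$. The preimage $E$ of $\gamma'_2$ bounds a disk containing all the $p_i$ on one side, and a one-holed torus $T_E$ on the other. The preimage of $\gamma'_3$ consists of two parallel copies of a nonseparating curve $A\subset T_E$. The monodromy is therefore
\[ t_{D'}\,t_E\,t_A^2. \]

We transport all these curves to $S$ along a distinguished system of paths.

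\begin{prop}\label{prop:relation}
In $\M(S)$ we have
\begin{equation}\label{eq:relation}
\big(t_Dt_{B_1}^2t_{B_2}^2t_{B_3}^2\big)\,\big(t_{C_1}t_{C_2}t_{C_3}t_{C_4}\big)\,\big(t_{D'}t_Et_A^2\big)=t_{\delta_1}^4t_{\delta_2}^4t_{\delta_3}^2t_{\delta_4}^2.
\end{equation}
\end{prop}

\begin{proof}
The product of the six local monodromies is trivial in the pure mapping class group of the torus with four marked points. So the left side equals $\prod t_{\delta_i}^{k_i}$ for some integers $k_i$. Cap off all boundary components except $\delta_i$. The abelianization of $\M(\Sigma_1^1)$ is $\Z$, where a nonseparating twist maps to $1$ and the boundary twist maps to $12$. The left side has twelve nonseparating twists. For $i=1,2$, the curves $D,D',E$ all become boundary parallel, so $k_i=4$. For $i=3,4$, the curve $E$ becomes boundary parallel while $D,D'$ become trivial, so $k_i=2$.
\end{proof}

\subsection{Two quadratic forms}

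\begin{prop}\label{prop:forms}
There are quadratic forms $q_1,q_2$ on $H_1(S;\Z_2)$ with the following values.
\[
\begin{array}{c|c|cccc|cc|cccc|c}
 & C_i&\delta_1&\delta_2&\delta_3&\delta_4& D&D'&B_1&B_2&B_3&A& \text{Arf invariant on } T_E\\ \hline
q_1&1&1&1&1&1&0&0&0&0&1&1&1\\
q_2&1&1&0&1&0&1&1&0&1&1&0&0
\end{array}
\]
\end{prop}

\begin{proof}
Let $q_0$ be the pull-back to $S$ of the form with Arf invariant $1$ on the closed torus. It equals $1$ on all nonseparating curves and $0$ on the $\delta_i$. Consider the meromorphic functions
\[ f_1=x(x-1),\qquad f_2=\ell\,\ell',\quad\text{where}\quad \ell=y+2w(x-1),\quad \ell'=y+x-1-w^2. \]
Modulo $2$, the divisor of $f_1$ on $Z$ is $p_1+p_2+p_3+p_4$. By \eqref{eq:F2}, the line $\ell=0$ meets the cubic at $p_1$, and twice at a point with $x=1+w^2$. By \eqref{eq:F3}, the line $\ell'=0$ meets it at $p_3$, and twice at a point with $x=1-w^2$. Both functions have a triple pole at infinity, so modulo $2$ the divisor of $f_2$ is $p_1+p_3$.

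Hence $\sqrt{f_j}$ defines an unbranched double cover of $Z\setminus\bigcup p_i$, that is, a class $\varphi_j\in H^1(Z\setminus\bigcup p_i;\Z_2)$. Its value on a loop is the winding number of $f_j$ modulo $2$. We put $q_j=q_0+\varphi_j|_S$. The vanishing cycles are null-homotopic in $Z\setminus\bigcup p_i$, so $q_j(C_i)=1$. The values on the $\delta_i$ are read off from the divisors.

The circle $\gamma_3$ encloses neither $0$ nor $1$, so $\varphi_1(B_3)=0$. The function $f_1$ has a meromorphic square root outside $\gamma'_2$, so $\varphi_1$ vanishes on $T_E$. This gives the entries for $q_1$ on $B_3$, $A$ and $T_E$.

On $\gamma_3$ we have $x-1=O(|w|^2)$. The two terms of \eqref{eq:F2} have sizes $|w|^5$ and $O(|w|^6)$, so on one of the two lifts of $\gamma_3$ we have, as $w\to0$,
\[ y\sim x-1-w^2,\qquad \ell\sim y,\qquad \ell'\sim 2y. \]
Thus $f_2$ winds twice, and $q_2(B_3)=1$. On $\gamma'_3$ we have $x\sim-w^2$. The two terms of \eqref{eq:F1} have sizes $|w|^5$ and $O(|w|^4)$, so on one lift of $\gamma'_3$ we have, as $w\to\infty$,
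\[ y\sim iw(x+w^2-1),\qquad \ell\sim-2w^3,\qquad \ell'\sim y. \]
Thus $f_2$ winds once, and $q_2(A)=0$. It follows that $q_2$ has Arf invariant $0$ on $T_E$.

The remaining entries follow from the relations $[D]=[D']=[\delta_1]+[\delta_2]$, $[B_1]=[B_3]+[\delta_3]$ and $[B_2]=[B_3]+[\delta_4]$, since the $\delta_i$ pair trivially with all classes.
\end{proof}

\subsection{The embeddings}
A \emph{block} is a relator $\rho=M\,V\,M'$ with the following properties:
\begin{itemize}
\item each of $M$ and $M'$ is a product of powers of twists along pairwise disjoint curves of types 1--4;
\item $V$ is a positive word, and $M^j(c)$ is admissible for every curve $c$ of $V$ and every $j\in\Z$.
\end{itemize}
The \emph{weight} of the block is the vector in $\Z^4$ whose $i$th entry is the total exponent, in $M$ and $M'$, of the twists along curves of type $i$.

\begin{prop}\label{prop:blocks}
For each $g\geq3$ there are blocks $\rho_1,\dots,\rho_5$ with the following invariants.
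\[
\begin{array}{c|c|r|c}
 &\text{weight}&\sigma&|V|\\ \hline
\rho_1&(-8,\,6,\,1,\,0)&1&4\\
\rho_2&(0,\,-2,\,0,\,1)&1&4\\
\rho_3&(0,\,4,\,0,\,-3)&-1&4\\
\rho_4&(0,\,4,\,-4,\,1)&-1&4\\
\rho_5&(9,\,0,\,-1,\,0)&-7&3
\end{array}
\]
\end{prop}

\begin{proof}
Glue a copy of $\Sigma_{g-3}^2$, containing the marked point, to $S$ along $\delta_1$ and $\delta_3$. We close up the result to a surface of genus $g$ in two ways:
\begin{itemize}
\item[(I)] join $\delta_2$ to $\delta_4$ by an annulus;
\item[(II)] attach a handle to $\delta_2$ and a disk to $\delta_4$.
\end{itemize}
The kernel of the map from $H_1(S;\Z_2)$ to the homology of the closed surface is spanned by $\delta_1+\delta_3=\delta_2+\delta_4$ in case (I), and by $\delta_2$ and $\delta_4$ in case (II). So both $q_1$ and $q_2$ extend over the closed surface in case (I). In case (II) the form $q_2$ extends, with any prescribed form on the attached handle.

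Adding the linear function $a\mapsto a\cdot\delta_1$ to an extension changes neither its values on $S$ nor those on the attached handle. It does change the Arf invariant, because $q_j(\delta_1)=1$. So we can give the extension the same Arf invariant as $q$, and then identify the closed surface with $\Sigma$ so that the extension becomes $q$.

Now \eqref{eq:relation} gives a relator $MVM'$ with
\[ M=t_Dt_{B_1}^2t_{B_2}^2t_{B_3}^2,\quad V=t_{C_1}t_{C_2}t_{C_3}t_{C_4},\quad M'=t_{D'}t_Et_A^2\,t_{\delta_1}^{-4}t_{\delta_2}^{-4}t_{\delta_3}^{-2}t_{\delta_4}^{-2}. \]
In case (II) we omit the trivial factor $t_{\delta_4}^{-2}$. In both cases $E$ bounds the handle $T_E$, and the curves $A,B_i,D,D',\delta_1,\delta_3$ are nonseparating in $\Sigma$. In case (I), so are $\delta_2$ and $\delta_4$. Since $D$ separates $S$, the map $M$ acts trivially on $H_1(S;\Z_2)$, so all the curves $M^j(C_i)$ are admissible. Thus we have a block, and Proposition~\ref{prop:forms} sorts its curves into types as follows.
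\[
\begin{array}{c|l|l|l|c|c}
 &\text{embedding}&\text{type 1}&\text{type 2}&\text{type 3}&\text{type 4}\\ \hline
\rho_1&\text{(I)},\ q_1& B_3,A,\delta_1,\delta_2,\delta_3,\delta_4& B_1,B_2,D,D'&E&\\
\rho_2&\text{(I)},\ q_2& B_2,B_3,D,D',\delta_1,\delta_3& B_1,A,\delta_2,\delta_4&&E\\
\rho_3&\text{(II)},\ q_2,\text{ even}& B_2,B_3,D,D',\delta_1,\delta_3& B_1,A&&E,\delta_2\\
\rho_4&\text{(II)},\ q_2,\text{ odd}& B_2,B_3,D,D',\delta_1,\delta_3& B_1,A&\delta_2&E
\end{array}
\]
Here ``even'' and ``odd'' refer to the attached handle. Adding up exponents gives the stated weights.

For $\rho_5$, take curves $a,b$ meeting once in an odd handle with boundary $d$. The element $t_a^3t_b$ has order three in $\mathrm{SL}(2,\Z)$, so its cube is a power of $t_d$. Abelianizing gives $(t_a^3t_b)^3=t_d$, which is a form of the $2$--chain relation. Thus
\[ \rho_5=t_a^9\cdot t_{b''}t_{b'}t_b\cdot t_d^{-1},\qquad\text{where } b'=t_a^{-3}(b),\quad b''=t_a^{-6}(b), \]
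is a relator. It is a block, since all nonseparating curves in an odd handle are admissible.

The exponent sums of $\rho_1,\dots,\rho_5$ are $3,3,5,5,11$, so \eqref{eq:genusone} gives the signatures.
\end{proof}

\begin{remark}
The polynomial $w^{-4}x^3F(w^2/x)$, with $b=w^2$, is the $2$--division polynomial of the curve $y^2+(1-b)xy-by=x^3-bx^2$, Tate's normal form for an elliptic curve with a point of order five. This is the origin of the family $Z$, although the proofs do not use it.
\end{remark}

\section{Proof of Theorem A}

We first combine the five blocks into fibrations of positive signature. From these we get a spin fibration of signature zero, and from that one all the others.

\subsection{Lefschetz fibrations with positive signature}

\begin{prop}\label{prop:positive}
For each $g\geq3$ there are integers $K,L$ and positive relators $W_k$, for $k\geq1$, consisting of admissible twists, such that
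\[ \sigma(W_k)=64k+K\qquad\text{and}\qquad |W_k|=4032k+L. \]
\end{prop}

\begin{proof}
We compute in $\widehat G$, using \eqref{eq:central}. Call a positive word in admissible twists an \emph{admissible word}. A conjugate of an admissible word by an element of $\widehat G_q$ is equal to an admissible word of the same length.

The relator $\Gamma$ expresses $t_{c_1}^{-1}$ as an admissible word in $G$. By Lemma~\ref{lem:types}, the inverse of every admissible twist has such an expression. So Lemma~\ref{lem:gen} implies:
\begin{equation}\label{eq:absorb}
\text{for every $h\in\widehat G_q$ there is $\kappa\in\Z$ such that $hz^\kappa$ is an admissible word.}
\end{equation}

\step{Iterating a block}
Let $\rho=MVM'$ be a block, and let $N\geq1$. The product
\[ V^{(N)}=\big(M^{-(N-1)}VM^{N-1}\big)\cdots\big(M^{-1}VM\big)\,V=M^{-N}(MV)^N \]
is an admissible word of length $N|V|$, by the definition of a block. Since $MV=z^{\sigma(\rho)}(M')^{-1}$, we have
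\begin{equation}\label{eq:iterate}
V^{(N)}=z^{N\sigma(\rho)}\,M^{-N}(M')^{-N}.
\end{equation}

\step{Balancing the weights}
Write $\rho_j=M_jV_jM'_j$ for the blocks of Proposition~\ref{prop:blocks}, and put
\[ (m_1,\dots,m_5)=(36,\,332,\,111,\,1,\,32). \]
The sum of the five weights with these coefficients is zero:
\[ -288+288=0,\quad 216-664+444+4=0,\quad 36-4-32=0,\quad 332-333+1=0. \]
On the other hand,
\[ \sum m_j\,\sigma(\rho_j)=36+332-111-1-224=32,\qquad \sum m_j|V_j|=2016. \]
So $U_k=V_1^{(2km_1)}\cdots V_5^{(2km_5)}$ is an admissible word of length $4032k$. By \eqref{eq:iterate},
\[ U_k=z^{64k}\,\Theta_k,\qquad\text{where}\quad \Theta_k=t_{a_1}^{2kn_1}\cdots t_{a_r}^{2kn_r}. \]
Here $r$, the curves $a_i$ and the integers $n_i$ do not depend on $k$. Each $a_i$ is of one of the four types, and for each type the corresponding $n_i$ add up to zero.

\step{Canceling at bounded cost}
Fix four disjoint curves, one of each type, and let $u_i$ be the one that has the type of $a_i$. By Lemma~\ref{lem:types} there is $h_i\in\widehat G_q$, independent of $k$, with $h_i(u_i)=a_i$. Put
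\[ T_i=t_{u_i}^{2kn_i},\qquad Q_0=1,\qquad Q_i=T_1\cdots T_i. \]
These elements lie in $\widehat G_q$, as all exponents are even. The $T_i$ commute, and the exponents of each type add up to zero, so $Q_r=1$. Therefore
\[ \Theta_k=\prod_{i=1}^r h_iT_ih_i^{-1}=\prod_{i=1}^r\big(Q_{i-1}h_iQ_{i-1}^{-1}\big)\big(Q_ih_i^{-1}Q_i^{-1}\big). \]
So $\Theta_k^{-1}$ is a product of conjugates, by elements of $\widehat G_q$, of the $2r$ fixed elements $h_i^{\pm1}$. Apply \eqref{eq:absorb} once to each of these fixed elements. We obtain $K$ and $L$, independent of $k$, such that $\Theta_k^{-1}z^K$ is an admissible word $U'_k$ of length $L$. Then $W_k=U_kU'_k$ equals $z^{64k+K}$ in $\widehat G$. This says that $W_k$ is a relator of signature $64k+K$.
\end{proof}

\subsection{Lefschetz fibrations with prescribed signatures}\label{sec:prescribed}

\begin{proof}[Proof of Theorem A]
Fix $k$ with $s=\sigma(W_k)>0$, and put
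\[ R=\big(\Gamma^{\,s}\,W_k^{\,4g(g+1)}\big)^2. \]
This is a positive relator in admissible twists, with $\sigma(R)=0$ and $m(R)$ even. Write $R=t_{c_1}R'$.

\step{Removing negative twists}
Let $\rho$ be a relator whose curves are all nonseparating. For each negative letter $t_c^{-1}$ of $\rho$, choose $\phi\in G$ with $\phi(c_1)=c$, taking $\phi\in G_q$ if $c$ is admissible. Replace the letter by the positive word obtained by applying $\phi$ to the curves of $R'$. The new word equals $t_c^{-1}$ in $\widehat G$, and it equals $t_c^{-1}t_\delta^{m(R)}$ in $\M(\Sigma_g^1)$. So we get a positive relator $\rho^+$ with nonseparating curves and
\begin{equation}\label{eq:plus}
\sigma(\rho^+)=\sigma(\rho),\qquad m(\rho^+)\equiv m(\rho)\ (\mathrm{mod}\ 2),\qquad |\rho^+|\equiv\varepsilon(\rho)\ (\mathrm{mod}\ |R|).
\end{equation}
If all curves of $\rho$ are admissible, so are those of $\rho^+$.

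\step{Non-spin examples}
Since $g\geq3$, there is a lantern relator $\Lambda$ with seven nonseparating curves. Let $\widetilde R$ be a global conjugate of $R$ that contains a curve of type~2. For $j\geq2$, the positive relator
\[ (\Lambda^\sigma)^+\,\widetilde R\,R^j \]
has signature $\sigma$. It contains the curves $c_1,\dots,c_{2g}$, so no form other than $q$ can be $1$ on all its curves. It also contains a curve with $q=0$. By Theorem~\ref{thm:spin}, the total space is not spin.

\step{Spin examples}
Let $\Xi$ be the $5$--chain relator on $c_1,\dots,c_5$. Its two boundary curves are homologous to $c_1+c_3+c_5$ modulo $2$, so all its curves are admissible. Also $\sigma(\Xi)=-16$ and $m(\Xi)=0$. For $\sigma$ divisible by $16$ and $j\geq2$, the positive relator
\[ (\Xi^{-\sigma/16})^+\,R^j \]
has signature $\sigma$. Its total space is spin by \eqref{eq:plus} and Theorem~\ref{thm:spin}.

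\step{Other properties}
All these fibrations have sections, as their relators hold in $G$, and all their vanishing cycles are nonseparating. Their total spaces are simply-connected, because the relators contain $\Gamma$. They are fiber sums of two Lefschetz fibrations, so they are minimal by \cite{Usher}. Their Euler characteristics increase with $j$, so different values of $j$ give non-homeomorphic manifolds.
\end{proof}

\begin{remark}
These examples are very large, and we have not tried to make them small. They also say nothing about the question in \cite{BH1} of whether every signature is realized by a holomorphic Lefschetz fibration over $\mathbb{CP}^1$.
\end{remark}

\section{Proofs of Corollary B and Theorem C}

\subsection{Prescribing the homeomorphism type}

\begin{proof}[Proof of Corollary B]
We first find a relator $\rho_0$ with admissible curves such that $\sigma(\rho_0)=m(\rho_0)=0$ and $\varepsilon(\rho_0)=4$.

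Say that a separating curve $d$ has an \emph{expression} $(s,n)$ if there is a word $\omega$ in admissible twists and their inverses, equal to $t_d$ in $\M(\Sigma_g^1)$, with $\sigma(\omega t_d^{-1})=s$ and $\varepsilon(\omega)=n$. By the chain relations, the boundary of an odd handle has an expression $(-7,12)$, and the boundary of a genus--$2$ subsurface with Arf invariant $1$ has an expression $(-23,40)$. Suppose that $d_1,d_2$ bound disjoint handles and that $d_3$ bounds a genus--$2$ subsurface spanned by them. By \eqref{eq:lantern}, expressions for any two of the $d_i$ yield one for the third, subject to
\[ (s_3,n_3)=(s_1+s_2-1,\ n_1+n_2). \]
So the boundary of an even handle has an expression $(-15,28)$.

A genus--$2$ subsurface with Arf invariant $0$ is spanned by two odd handles, and also by two even handles. Its boundary thus has expressions $(-15,24)$ and $(-31,56)$. The second word times the inverse of the first is a relator with $\sigma=-16$, $\varepsilon=32$ and $m=0$. Since $\sigma(\Xi)=-16$ and $\varepsilon(\Xi)=28$, multiplying by $\Xi^{-1}$ gives $\rho_0$.

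For an almost complex $4$--manifold, $\eu+\sigma$ is divisible by $4$. So $|R|$ is divisible by $4$, and by \eqref{eq:plus} the greatest common divisor of $|R|$ and $|\rho_0^+|$ is exactly $4$. Hence every large multiple of $4$ is the length of a product of copies of $R$ and $\rho_0^+$. Appending such a product to an example from Section~\ref{sec:prescribed} preserves its signature, its simple connectivity and, by Theorem~\ref{thm:spin}, its spin type. Adding $4$ to the length adds $2$ to $b_2^+$. So every sufficiently large odd value of $b_2^+$ is realized with signature $\sigma$ by a non-spin example, and also by a spin example if $16$ divides $\sigma$. For large $b_2^+$ the intersection form is indefinite, and so it is determined by its rank, signature and parity. The corollary follows from the theorems of Rokhlin and Freedman \cite{Freedman}.
\end{proof}

\subsection{Slopes}
The cancellation in Proposition~\ref{prop:positive} has a simple analogue for fibrations over the torus.

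\begin{prop}\label{prop:torus}
Let $X\to T^2$ be a genus--$g$ Lefschetz fibration with $n$ nodes. Then there are simply-connected genus--$g$ Lefschetz fibrations $Y_N\to S^2$, for $N\geq1$, with $Nn+O(1)$ nodes and signature $N\sigma(X)+O(1)$.
\end{prop}

\begin{proof}
Let $a,b\in\M(\Sigma_g)$ be the monodromies along two dual curves in the base. Pull $X$ back by the $N$--fold cyclic cover of $T^2$ that unwraps the second curve. The result has signature $N\sigma(X)$. It is the union of a Lefschetz fibration over a disk, with $Nn$ nodes, and a surface bundle over a one-holed torus, with boundary monodromy $[a,b^N]$.

Fix positive factorizations of $a$ and $a^{-1}$ into nonseparating twists, with the first containing $\Gamma$. Then $[a,b^N]=a\cdot b^Na^{-1}b^{-N}$ has a positive factorization of length independent of $N$. Replace the surface bundle by the corresponding Lefschetz fibration over a disk, and call the result $Y_N$. It is simply-connected, since the curves of $\Gamma$ are among its vanishing cycles. The pieces removed and inserted have second Betti numbers bounded independently of $N$. So the claim on the signature follows from Novikov additivity.
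\end{proof}

\begin{proof}[Proof of Theorem C]
The quantities $3\sigma+2n$ and $\sigma+n>0$ are additive under fiber sums. So if two slopes occur in genus $g$, every rational number between them occurs too. \c{C}engel and Korkmaz \cite{CK} constructed fibrations with slopes arbitrarily close to $2$ in each genus $g\geq3$. By Proposition~\ref{prop:positive}, the slopes of the fibrations $X_{W_k}$ converge to
\[ \frac{4\,(3\cdot64+2\cdot4032)}{64+4032}=\frac{129}{16}. \]
This proves the first assertion.

Baykur, Stipsicz and Szab\'o \cite[Theorem~A]{BSS} constructed a genus--$19$ Lefschetz fibration over $T^2$ with three nodes and signature $1$, modeled on the Albanese fibration of the Cartwright--Steger surface. Proposition~\ref{prop:torus} turns it into simply-connected fibrations $Y_N\to S^2$ with $\eu(Y_N)=3N+O(1)$ and $\sigma(Y_N)=N+O(1)$. Their slopes converge to $9$, which proves the remaining assertions.
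\end{proof}

\end{document}
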